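\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Inv}{Inv}
\newcommand{\Lch}{\check\Lambda}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\let\leq\leqslant
\let\geq\geqslant
\numberwithin{equation}{section}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{example}[subsubsection]{Example}

\begin{document}

\title[The sharp comparison theorem]{The sharp comparison theorem for the Harder-Narasimhan stratification via galleries of Borel reductions}
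\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group and $P$ a parabolic subgroup. We determine exactly which Harder-Narasimhan strata of $\Bun_G$ contain a bundle with a $P$-reduction of given degree, on a curve of any genus in any characteristic. We do the same when the Harder-Narasimhan type of the Levi bundle is prescribed, and we compute the dimensions of the corresponding loci in $\Bun_P$. This replaces the necessary inequality in Schieder's theorem on the stratification by an explicit necessary and sufficient condition. For $\GL_n$ it classifies the triples of Harder-Narasimhan polygons occurring in short exact sequences. The answer is the same for all curves of positive genus, and is also computed by a straightening rule. As a consequence it gives a non-recursive solution of the extension problem for vector bundles on the Fargues-Fontaine curve.
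\end{abstract}

\maketitle

\section{Introduction}

\ssec{Overview}

Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$, and let $G$ be a connected reductive group over $k$. The main theorem of Schieder's article \cite[Thm.~2.3.3]{Sch} describes the Harder-Narasimhan strata $\Bun_G^{P,\lambda}$ of the moduli stack of $G$-bundles. Its part $(d)$, which comes from his \emph{comparison theorem}, relates the strata to arbitrary parabolic reductions: if the image of a component $\Bun_{P_2,\lambda_2}$ of $\Bun_{P_2}$ meets the stratum $\Bun_G^{P_1,\lambda_1}$, then the slopes satisfy
\begin{equation}\label{old}
\phi_{P_1}(\lambda_1)\ \geq\ \phi_{P_2}(\lambda_2).
\end{equation}
The same images are the terms of the formula for the closure of a stratum in part $(f)$ of that theorem.

Condition \eqref{old} is far from sufficient. For instance, a vector bundle with Harder-Narasimhan slopes $(\frac12,\frac12,-\frac12,-\frac12)$ never has a subbundle of rank $2$ and degree $0$, although \eqref{old} allows one. The purpose of this article is to find the exact condition, with no restriction on the group, the parabolics, the genus or the characteristic.

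\ssec{Main results}

\sssec{The criterion}
To the degree $\lambda$ of a $P$-bundle we attach an integral coweight $\fl\lambda$ by rounding down its slope. To each double coset representative $w$ in the Weyl group we attach a monoid $C_w$ generated by an explicit set of coroots. We prove that a bundle in $\Bun_G^{P_1,\lambda_1}$ can have a $P_2$-reduction of degree $\lambda_2$ with semistable Levi bundle if and only if
$$w^{-1}\fl{\lambda_1}-\fl{\lambda_2}\ \in\ C_w\qquad\text{for some } w.$$
(In genus $0$ one assumes that semistable Levi bundles of the two degrees exist.) If semistability is not required, the condition is the same one taken modulo the coroots of the Levi of $P_2$. This is the optimal form of \eqref{old}. In both cases we also find the dimension of the locus of such reductions. See Theorem~\ref{main}\,$(a)$--$(c)$.

\sssec{The straightening rule}
The criterion does not involve the curve, so its properties can be studied on a complex elliptic curve. In this way we show that for an antidominant slope every type below that of the split bundle occurs, and that the set of types which occur can be computed in stages through any intermediate parabolic (Theorem~\ref{main}\,$(d)$, $(e)$). The second statement is not formal. When $g\geq2$ each stage may force the intermediate bundle into a proper closed subset of its stratum, and there is no evident reason for the two subsets to meet.

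\sssec{Earlier work}
Besides \eqref{old}, the closest statement for general $G$ known to us is the inequality \cite[Prop.~4.4.4]{Sch}, a necessary condition which takes the relative position of two reductions into account.

For $\GL_n$, a maximal parabolic and the open stratum, the existence question is the semistable form of Lange's conjecture, for which see Russo and Teixidor i Bigas \cite{RT}. The Borel subgroup of $\GL_3$ and the open stratum are treated by Hitching and Zamora \cite{HZ}. Extensions of vector bundles on $\mathbb P^1$ were studied by Schlesinger \cite{Schl}. Friedman and Morgan \cite{FM} determined the closures of the strata over a complex elliptic curve; we use their theorem in the proof of part~$(d)$.

On the Fargues-Fontaine curve, extensions of two semistable vector bundles were classified in \cite{BFH}. Hong \cite{Hong} gave an explicit criterion when one of the three bundles is semistable, and Chen and Tong \cite{CT} gave a recursive answer in general. Our criterion turns out to be valid there too (Corollary~\ref{FF}).

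\sssec{The method}
We join two parabolic reductions by a gallery of Borel reductions, that is, by a section of a bundle of Bott-Samelson varieties. The stack of galleries is smooth, and each end of a gallery can be deformed freely inside the Levi subgroup at that end. The two semistability conditions can therefore be imposed independently.

Several ingredients have classical origins. The relation between the degrees of adjacent Borel reductions underlies Behrend's complementary polyhedra \cite{Beh}. The monoid spanned by the inversions of $w$ is familiar from the Gindikin-Karpelevich formula for the constant term of an Eisenstein series, as in Harder's work \cite{Har}. The rounding $\fl\lambda$ is the analogue of the best integral approximation of a Newton point used by Hamacher and Viehmann \cite{HV}.

\ssec{Structure of the article}

Section~\ref{S2} fixes notation and states the theorem, with complements and examples. Section~\ref{S3} studies galleries. In Section~\ref{S4} we prove the criterion and the dimension formula. Section~\ref{S5} treats elliptic curves and finishes the proof of the theorem. Section~\ref{S6} derives the complements.

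\section{The main theorem}\label{S2}

\ssec{The setting}

\sssec{Notation related to the group}
Fix $T\subset B\subset G$. We write $\Lch_G$ for the coweight lattice, $R\supset R_+$ for the roots, $\alpha_i$ ($i\in\mathcal I$) for the simple roots, $\check\beta$ for the coroot of $\beta$, and $\rho$ for the half-sum of $R_+$. The Weyl group is $W$, with longest element $w_0$. For rational coweights, $\kappa\leq\nu$ means that $\nu-\kappa$ is a nonnegative rational combination of simple coroots. The letters $\kappa,\lambda,\mu,\nu$ always stand for coweights or their classes.

All parabolics are standard. A parabolic $P$ has unipotent radical $U(P)$ and Levi $M$, with data $\mathcal I_M$, $R_M$, $\check R_M$, $\rho_M$. We put $\Lch_{G,P}=\Lch_G/\BZ\check R_M$. The \emph{slope} $\phi_P(\lambda)$ of $\lambda\in\Lch_{G,P}$ is the rational coweight which is orthogonal to $R_M$ and congruent modulo $\BQ\check R_M$ to the lifts of $\lambda$. By a \emph{pair} we mean $(P,\lambda)$ with $\lambda\in\Lch_{G,P}$.

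\sssec{The stratification}\label{recall}
We use the following facts from \cite[Secs.~2, 3.1, 6.1]{Sch}. The connected components $\Bun_{P,\lambda}$ of the smooth stack $\Bun_P$ are indexed by the degree $\lambda\in\Lch_{G,P}$. A $B$-bundle of degree $\kappa$ and a weight $\chi$ give a line bundle of degree $\langle\kappa,\chi\rangle$. Each $\Bun_{P,\lambda}$ is schematic, separated and of finite type over $\Bun_G$. The open substack $\Bun^{ss}_{P,\lambda}$ where the Levi bundle is semistable consists of the $P$-bundles all of whose $B$-reductions have degree $\leq\phi_P(\lambda)$.

A pair is an \emph{HN type} if $\langle\phi_P(\lambda),\alpha_i\rangle>0$ for all $i\notin\mathcal I_M$. In that case $\Bun^{ss}_{P,\lambda}$ maps onto a locally closed substack $\Bun_G^{P,\lambda}$ by a finite morphism which is bijective on geometric points. These substacks partition $\Bun_G$. For HN types we write $(P,\lambda)\leq(P',\lambda')$ if $\lambda,\lambda'$ have the same image in $\Lch_{G,G}$ and $\phi_P(\lambda)\leq\phi_{P'}(\lambda')$.

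\ssec{Integral parts and the monoids $C_w$}

\sssec{The integral part of a degree}
For a pair $(P,\lambda)$, let $\fl\lambda\in\Lch_G$ be the unique lift of $\lambda$ with
$$\phi_P(\lambda)-\fl\lambda\ \in\ \sum_{i\in\mathcal I_M}[0,1)\,\check\alpha_i .$$
Thus a lift $\kappa$ of $\lambda$ satisfies
\begin{equation}\label{floor}
\kappa\leq\phi_P(\lambda)\quad\Longleftrightarrow\quad \kappa\in\fl\lambda-\sum_{i\in\mathcal I_M}\BZ_{\geq0}\,\check\alpha_i .
\end{equation}
We call the pair \emph{realizable} if $\Bun_{P,\lambda}^{ss}\neq\emptyset$. Every pair is realizable when $g\geq1$. When $g=0$ the condition is $\fl\lambda=\phi_P(\lambda)$. Both facts are known, and are recovered in Section~\ref{generic}.

\sssec{The monoids}\label{monoids}
Given $P_1,P_2$, let $W_{1,2}$ be the set of shortest representatives of $W_{M_1}\backslash W/W_{M_2}$. These are the $w$ with $w^{-1}R_{M_1,+}\subset R_+$ and $wR_{M_2,+}\subset R_+$. Put
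$$\Inv(w)=\{\beta\in R_+\mid w\beta\notin R_+\}.$$
Let $C_w\subset\Lch_G$ be the monoid generated by the coroots of the roots in
$$\Inv(w)\ \cup\ w^{-1}R_{M_1,+}\ \cup\ (-R_{M_2,+}).$$

By \cite[Sec.~4.2]{Sch}, the set $w^{-1}R_{M_1}\cap R_{M_2}$ is the root system of the Levi $L_w$ of a parabolic $Q_w\subset P_2$. Moreover $w$ takes the simple roots of $L_w$ to simple roots, and
\begin{equation}\label{LQ}
L_w\ \subset\ w^{-1}P_1w\cap P_2\ \subset\ Q_w .
\end{equation}

\sssec{Numerical data}
Fix pairs $(P_1,\lambda_1)$, $(P_2,\lambda_2)$ and $w\in W_{1,2}$. A \emph{$w$-datum} $(\kappa_1,\kappa_2,n)$ consists of lifts $\kappa_i\in\Lch_G$ of $\lambda_i$ and integers $n_\beta\geq0$, for $\beta\in\Inv(w)$, such that
$$\kappa_1\leq\phi_{P_1}(\lambda_1),\qquad w^{-1}\kappa_1-\kappa_2=\sum_\beta n_\beta\check\beta .$$
It is \emph{semistable} if also $\kappa_2\leq\phi_{P_2}(\lambda_2)$. With $|n|=\sum n_\beta$, its \emph{dimension} is the number
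\begin{equation}\label{d}
(g-1)\dim(w^{-1}P_1w\cap P_2)+|n|-\langle\kappa_1+\kappa_2,\rho\rangle+\langle\kappa_2,2\rho_{L_w}\rangle .
\end{equation}

\ssec{Statement of the theorem}

For a pair $(P_2,\lambda_2)$, let $\CH_G(P_2,\lambda_2)$ be the set of HN types $(P_1,\lambda_1)$ such that
\begin{equation}\label{crit}
w^{-1}\fl{\lambda_1}-\fl{\lambda_2}\in C_w\quad\text{for some }w\in W_{1,2}.
\end{equation}
This set depends only on the root datum. If $P'$ is a parabolic with Levi $M'$, we identify pairs for $M'$ with pairs $(P,\lambda)$ for $G$ such that $P\subset P'$.

\begin{theorem}\label{main}
Let the genus of $X$ and the characteristic of $k$ be arbitrary. Let $(P_1,\lambda_1)$ be a realizable HN type, and let $(P_2,\lambda_2)$ be any pair.
\begin{itemize}
\item[$(a)$] The image of $\Bun_{P_2,\lambda_2}$ meets $\Bun_G^{P_1,\lambda_1}$ if and only if
$$w^{-1}\fl{\lambda_1}-\fl{\lambda_2}\in C_w+\BZ\check R_{M_2}\quad\text{for some }w\in W_{1,2}.$$

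\item[$(b)$] Suppose that $(P_2,\lambda_2)$ is realizable. The image of $\Bun^{ss}_{P_2,\lambda_2}$ meets $\Bun_G^{P_1,\lambda_1}$ if and only if \eqref{crit} holds.

\item[$(c)$] The dimension of the preimage of $\Bun_G^{P_1,\lambda_1}$ in $\Bun_{P_2,\lambda_2}$ is the maximum of \eqref{d} over all $w\in W_{1,2}$ and all $w$-data. In the situation of $(b)$, the dimension of its preimage in $\Bun^{ss}_{P_2,\lambda_2}$ is the maximum over the semistable data.

\item[$(d)$] If $-\phi_{P_2}(\lambda_2)$ is dominant, then $\CH_G(P_2,\lambda_2)$ consists of all HN types which have the same image as $\lambda_2$ in $\Lch_{G,G}$ and have slope $\leq w_0\phi_{P_2}(\lambda_2)$.

\item[$(e)$] For every parabolic $P'\supset P_2$, with Levi $M'$,
$$\CH_G(P_2,\lambda_2)\ =\bigcup_{(P,\lambda)\in\CH_{M'}(P_2,\lambda_2)}\CH_G(P,\lambda).$$
\end{itemize}
\end{theorem}

\ssec{Remarks and complements}

\sssec{Prescribing the type of the Levi bundle}
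Let $(P_2,\lambda_2)$ be an HN type for the Levi $M'$ of some $P'\supset P_2$. The $P'$-bundles whose Levi bundle has this type are exactly those induced from $\Bun^{ss}_{P_2,\lambda_2}$. So part $(b)$ determines all pairs of strata which are linked by the correspondence $\Bun_{M'}\leftarrow\Bun_{P'}\to\Bun_G$.

\sssec{Finiteness}\label{shift}
For $\eta\in\BZ\check R_{L_w}$, replacing $(\kappa_1,\kappa_2)$ by $(\kappa_1-w\eta,\kappa_2-\eta)$ does not change \eqref{d}, since $\langle w\eta,\rho\rangle=\langle\eta,\rho\rangle=\langle\eta,\rho_{L_w}\rangle$. Up to such shifts there are finitely many $w$-data. Indeed, pairing their defining equation with $\rho-\rho_{M_2}$ bounds the $n_\beta$, as well as the coefficients of $\fl{\lambda_1}-\kappa_1$ at the simple coroots outside $w\check R_{L_w}$. Thus $(a)$--$(c)$ are finite computations.

Note that $(c)$ concerns the locus in $\Bun_{P_2}$. We do not compute the dimension of its image in $\Bun_G$.

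\sssec{Straightening}\label{straight}
Suppose that a pair $(P,\lambda)$ is not an HN type. Choose any $i\notin\mathcal I_M$ with $\langle\phi_P(\lambda),\alpha_i\rangle\leq0$, and put $\mathcal I_{M'}=\mathcal I_M\cup\{i\}$. Then $(d)$, applied to $M'$, lists the set $\CH_{M'}(P,\lambda)$. Replace the pair by all members of this list, and repeat.

\begin{corollary}\label{corstraight}
Whatever the choices of $i$, this process stops, and its output is $\CH_G(P,\lambda)$.
\end{corollary}

Part $(d)$ also shows that the order on types is realized by degenerations of a single bundle. This is stronger than the statement about closures of strata which is asked for in the introduction of \cite{FM}.

\begin{corollary}\label{iso}
Let $\tau\leq\tau'$ be realizable HN types. There is a family of $G$-bundles over $\mathbb A^1$ whose fibers away from $0$ are all isomorphic and of type $\tau$, and whose fiber at $0$ has type $\tau'$.
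\end{corollary}

\ssec{Examples for $G=\GL_n$}

Assume $g\geq1$. Fix a concave lattice polygon with slopes $\nu_1\geq\dots\geq\nu_n$, and put $N_r=\nu_1+\dots+\nu_r$. Subbundles are understood to be saturated.

\begin{example}\label{sub}
Let $0<r<n$. Some vector bundle with this Harder-Narasimhan polygon has a subbundle of rank $r$ and degree $d$ if and only if
$$\begin{cases}
d\leq N_r&\text{when }\nu_r=\nu_{r+1},\\
d=N_r\ \text{ or }\ d\leq N_r-\lceil\nu_r\rceil+\lfloor\nu_{r+1}\rfloor&\text{when }\nu_r>\nu_{r+1}.
\end{cases}$$
\end{example}

Next prescribe the ranks and degrees of the successive quotients of a filtration, with total rank $n$ and total degree $N_n$. They form a lattice path, not necessarily concave, whose edges divide $\{1,\dots,n\}$ into blocks. Let $D_r$ be its height at $r$, and put
$$a_i=\fl{N_i}-\fl{N_{i-1}},\qquad b_i=\fl{D_i}-\fl{D_{i-1}}.$$

\begin{example}\label{gl}
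The following are equivalent.
\begin{itemize}
\item[(i)] Some bundle with the given polygon has a filtration with semistable quotients of the prescribed ranks and degrees.
\item[(ii)] For some permutation $w\in W_{1,2}$ we have $\sum_{i\in S}a_{w(i)}\geq\sum_{i\in S}b_i$ for every $S\subset\{1,\dots,n\}$ which has the following two properties for all $i<j$. If $\nu_{w(i)}\leq\nu_{w(j)}$ and $j\in S$, then $i\in S$. If $i,j$ lie in one block and $i\in S$, then $j\in S$.
\item[(iii)] The polygon can be reached from the path by repeating the following move. Take two consecutive edges of weakly increasing slope, and replace them by a concave lattice path with the same endpoints and strictly decreasing slopes, lying on or below the path obtained by exchanging the two edges.
\end{itemize}
\end{example}

Taking for the path the polygon of $A$ followed by that of $A'$, we obtain all triples of polygons which occur in exact sequences $0\to A\to E\to A'\to0$.

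\begin{corollary}\label{FF}
Example~\ref{gl} also holds for vector bundles on the Fargues-Fontaine curve of a $p$-adic field and an algebraically closed perfectoid field of characteristic $p$.
\end{corollary}

\section{Galleries of Borel reductions}\label{S3}

Nonemptiness, dimension and HN types are unaffected by an extension of algebraically closed fields, so we assume from now on that $k$ is uncountable. Put $K=k(X)$. Bundles under $G$ and its parabolics are trivial over $K$, and a parabolic reduction over $K$ extends uniquely to $X$. We write $V_F$ for the twist of $V$ by a bundle $F$.

\ssec{The stack of galleries}

\sssec{Definition}
For each $w\in W$ fix a reduced word $w=s_{i_1}\cdots s_{i_\ell}$, and put
$$w_j=s_{i_1}\cdots s_{i_j},\qquad \beta_j=s_{i_\ell}\cdots s_{i_{j+1}}\alpha_{i_j}.$$
The $\beta_j$ enumerate $\Inv(w)$. Let $P^i$ be the parabolic whose Levi has the single simple root $\alpha_i$. The Bott-Samelson variety $Z$ consists of the sequences $(b_0,\dots,b_\ell)$ in $G/B$ such that $b_0$ is the base point and $b_{j-1},b_j$ have the same image in $G/P^{i_j}$. It is a tower of $\mathbb P^1$-bundles with an action of $B$. The open subset $Z^\circ$ where consecutive terms are distinct is mapped isomorphically onto $BwB/B$ by $b_\ell$.

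A \emph{gallery of type $w$} is a $B$-bundle $F^0$ on $X$ with a section $\sigma$ of $Z_{F^0}$ which generically lies in $Z^\circ_{F^0}$. Equivalently, it is a $G$-bundle with $B$-reductions $F^0,\dots,F^\ell$ such that $F^{j-1}$ and $F^j$ are generically distinct and induce the same $P^{i_j}$-reduction. Galleries form an open substack $\CG_w$ of the stack of maps $X\to B\backslash Z$. Reading a gallery backwards identifies $\CG_w$ with the stack for $w^{-1}$ and the reversed word.

Reductions $F_{P_1},F_{P_2}$ of one $G$-bundle define a map $X\to P_1\backslash G/P_2$. They are \emph{in generic position} $w\in W_{1,2}$ if the generic point goes to the cell of $w$.

\begin{lemma}\label{join}
If $F_{P_1},F_{P_2}$ are in generic position $w$, then there is a gallery of type $w$ such that $F^0$ is a reduction of $F_{P_1}$ and $F^\ell$ is a reduction of $F_{P_2}$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition of $G(K)$, the $G$-bundle has a trivialization over $K$ in which the reductions are the points $P_1\in G/P_1$ and $wP_2\in G/P_2$. Extend the points $w_jB$ to $X$.
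\end{proof}

\sssec{Numerical invariants}
Let $\kappa^j$ be the degree of $F^j$. The reductions $F^{j-1},F^j$ are distinct sections of one ruled surface; let $n_j\geq0$ be their intersection number. We write $\sigma^*T_Z$ for the pullback of the vertical tangent bundle of $Z_{F^0}$.

\begin{lemma}\label{degrees}
For every gallery of type $w$,
$$w^{-1}\kappa^0-\kappa^\ell=\sum_jn_j\check\beta_j,\qquad \deg\sigma^*T_Z=\langle\kappa^0-\kappa^\ell,\rho\rangle+|n|.$$
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_{i_j}$. The two sections have self-intersections $-\langle\kappa^{j-1},\alpha\rangle$ and $-\langle\kappa^j,\alpha\rangle$. Their difference has square zero, so $2n_j=-\langle\kappa^{j-1}+\kappa^j,\alpha\rangle$. Since $\kappa^j-\kappa^{j-1}\in\BZ\check\alpha$, it follows that
\begin{equation}\label{step}
\kappa^j=s_\alpha\kappa^{j-1}-n_j\check\alpha,\qquad \kappa^{j-1}=s_\alpha\kappa^j-n_j\check\alpha .
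\end{equation}
Iterating the first equation gives the first formula. The bundle $\sigma^*T_Z$ is filtered by line bundles of degrees $-\langle\kappa^j,\alpha_{i_j}\rangle$. By the second equation these degrees equal $\langle\kappa^{j-1}-\kappa^j,\rho\rangle+n_j$, and we sum over $j$.
\end{proof}

Set $n_{\beta_j}=n_j$. By \eqref{step}, the galleries with given $\kappa^0=\kappa$ and given $n$ form an open and closed substack $\CG_w(\kappa,n)$, on which all $\kappa^j$ are constant. It is locally closed in the fiber product of the $\Bun_{B,\kappa^j}$ over $\Bun_G$, hence schematic and of finite type over $\Bun_G$.

\ssec{Existence and deformation of galleries}

\begin{proposition}\label{exist}
The stack $\CG_w(\kappa,n)$ is nonempty for all $\kappa\in\Lch_G$ and $n\in\BZ_{\geq0}^\ell$.
\end{proposition}

\begin{proof}
We specify a $G$-bundle with a trivialization over $K$ by giving, at finitely many points $x$, a transition element $h_x\in G(K)$ to a trivialization near $x$. The points $w_mB$ extend to a gallery. The contribution of $x$ to its $m$-th intersection number is the order of contact of $h_xw_{m-1}B$ and $h_xw_mB$, viewed as $\CO_{X,x}$-points of $G/B$.

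For each $j$ with $n_j>0$ choose a separate point $x$, with local parameter $t$. Put $\gamma=w_{j-1}\alpha_{i_j}$ and $h_x=u_\gamma(t^{-n_j})$, where $u_\gamma$ parametrizes the root subgroup. As the word is reduced, $w_m^{-1}\gamma$ is positive exactly when $m<j$. With suitable normalizations we have $u_\gamma(a)\in u_{-\gamma}(a^{-1})\,s_\gamma T\,u_{-\gamma}(a^{-1})$. Hence
$$h_xw_mB=\begin{cases}w_mB&\text{if }m<j,\\ u_{-\gamma}(t^{n_j})\,s_\gamma w_mB&\text{if }m\geq j.\end{cases}$$
For $m\neq j$, the terms with indices $m-1$ and $m$ are distinct at $t=0$. Since $s_\gamma w_j=w_{j-1}$, the terms with indices $j-1$ and $j$ have contact of order $n_j$. So the gallery has the invariants $n$.

Finally, at one more point take $h_x=\xi(t)$ with $\xi\in\Lch_G$. This element fixes all $w_mB$, so it does not change $n$. It changes $\kappa^0$ by $\pm\xi$, which is arbitrary.
\end{proof}

For a parabolic $P$ we write $B_M=B/U(P)$, a Borel subgroup of $M$.

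\begin{proposition}\label{smooth}
\begin{itemize}
\item[]
\item[$(a)$] The stack $\CG_w(\kappa^0,n)$ is smooth of pure dimension
$$\dim\Bun_{B,\kappa^0}+\chi(\sigma^*T_Z)=(g-1)(\dim B-\ell)+|n|-\langle\kappa^0+\kappa^\ell,\rho\rangle .$$
\item[$(b)$] If $w\in W_{1,2}$, then the two maps
$$\Bun_{B_{M_1},\kappa^0}\ \longleftarrow\ \CG_w(\kappa^0,n)\ \longrightarrow\ \Bun_{B_{M_2},\kappa^\ell}$$
given by $F^0/U(P_1)$ and $F^\ell/U(P_2)$ are smooth.
\end{itemize}
\end{proposition}

\begin{proof}
Let $U=B$ in case $(a)$ and $U=U(P_1)$ in case $(b)$, with Lie algebra $\mathfrak u$. The tangent space of $BwB/B$ at $wB$ is the sum of the root spaces with $\gamma>0$ and $w^{-1}\gamma<0$. In case $(b)$ none of these roots belongs to $R_{M_1}$. So in both cases $\mathfrak u$ surjects onto this tangent space. As $U$ is normal in $B$, the same is true at every point of $Z^\circ$. For a gallery, the map $\mathfrak u_{F^0}\to\sigma^*T_Z$ therefore has torsion cokernel, and since $X$ is a curve,
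\begin{equation}\label{surj}
H^1(X,\mathfrak u_{F^0})\longrightarrow H^1(X,\sigma^*T_Z)\quad\text{is surjective.}
\end{equation}

We check the infinitesimal criterion for $\CG_w\to\Bun_{B/U}$. Take a small extension of local Artin $k$-algebras with kernel $I$, a gallery over the quotient ring, and a lift of its $B/U$-bundle. The $B$-bundle lifts compatibly, because $H^2(X,\mathfrak u_{F^0})=0$. The obstruction to lifting $\sigma$ then lies in $H^1(X,\sigma^*T_Z)\otimes I$. Altering the lift of the $B$-bundle by a class in $H^1(X,\mathfrak u_{F^0})\otimes I$ alters the obstruction by the image of that class. By \eqref{surj} we can make it vanish. Thus $\CG_w$ is smooth, and so is the left map in $(b)$. The right map is the left map for the reversed gallery.

The tangent complex of $B\backslash Z$ is $[\mathfrak b\to T_Z]$ in degrees $-1,0$, so the dimension is $\chi(\sigma^*T_Z)-\chi(\mathfrak b_{F^0})$. Here
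$$-\chi(\mathfrak b_{F^0})=\dim\Bun_{B,\kappa^0}=(g-1)\dim B-\langle\kappa^0,2\rho\rangle,$$
and Lemma~\ref{degrees} gives the stated value.
\end{proof}

\section{Comparing two reductions}\label{S4}

\ssec{Borel reductions of semistable bundles}\label{generic}

We begin with the case of the open stratum and the Borel subgroup. It will be applied to the two Levi subgroups.

First let $g=0$. By the theorem of Grothendieck and Harder, every $G$-bundle on $\mathbb P^1$ is induced from a $T$-bundle, say of degree $\xi$. If the bundle is semistable of degree $\lambda$, then $w\xi\leq\phi_G(\lambda)$ for all $w\in W$. The average of the $w\xi$ is $\phi_G(\lambda)$, so $\xi=\phi_G(\lambda)=\fl\lambda$. Conversely, a central $\xi$ gives a central twist of the trivial bundle, which is semistable.

\begin{proposition}\label{ss}
Let $\lambda\in\Lch_{G,G}$, and if $g=0$ assume that $(G,\lambda)$ is realizable. Let $\kappa\leq\phi_G(\lambda)$ be a lift of $\lambda$. Then the $B$-bundles inducing a semistable $G$-bundle form a dense open substack of $\Bun_{B,\kappa}$.
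\end{proposition}

\begin{proof}
The substack is open and $\Bun_{B,\kappa}$ is irreducible, so we need only one point.

If $g=0$, a semistable bundle has a $B$-reduction of degree $\xi=\fl\lambda$, and $\xi-\kappa$ is a sum of simple coroots. By \cite[Sec.~6.1]{Sch} the bundle lies in the image of Drinfeld's compactification $\overline{\Bun}_{B,\kappa}$, in which $\Bun_{B,\kappa}$ is dense. The claim follows since semistability is open.

Let $g\geq1$. Suppose that $F^0\in\Bun_{B,\kappa}$ induces an unstable bundle, whose canonical reduction $F_P$ has slope $\nu$. Lemma~\ref{join}, for the parabolics $B$ and $P$, gives an element $w$ with $wR_{M,+}\subset R_+$ and a gallery of type $w$ from $F^0$ to a reduction $F^\ell$ of $F_P$. Since the Levi bundle of $F_P$ is semistable,
$$\kappa^\ell=\nu-\sum_{i\in\mathcal I_M}c_i\check\alpha_i,\qquad c_i\geq0 .$$
We have $\langle\kappa^\ell,\rho-\rho_M\rangle=\langle\nu,\rho-\rho_M\rangle>0$. On the other hand $\langle\kappa,\rho-\rho_M\rangle\leq0$, because $\kappa\leq\phi_G(\lambda)$ and $\rho-\rho_M$ is dominant. Hence $w\neq1$.

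Substituting the first formula of Lemma~\ref{degrees} into the second gives
$$\deg\sigma^*T_Z=\langle\nu,w^{-1}\rho-\rho\rangle-\sum_{i\in\mathcal I_M}c_i\bigl(\langle w\check\alpha_i,\rho\rangle-1\bigr)+\sum_jn_j\bigl(1+\langle w\check\beta_j,\rho\rangle\bigr).$$
The $w\check\alpha_i$ are positive coroots and the $w\check\beta_j$ are negative ones, so the last two terms contribute at most $0$. The first term is $-\sum_j\langle\nu,\beta_j\rangle$. It is negative, since $\Inv(w)$ is nonempty and disjoint from $R_M$. As $g\geq1$, we get $\chi(\sigma^*T_Z)<0$. By Proposition~\ref{smooth}\,$(a)$,
$$\dim\CG_w(\kappa,n)<\dim\Bun_{B,\kappa}.$$
So the unstable locus in $\Bun_{B,\kappa}$ is covered by the images of countably many stacks of smaller dimension, under schematic maps of finite type. Since $k$ is uncountable, it is not all of $\Bun_{B,\kappa}$.
\end{proof}

Taking $\kappa=\fl\lambda$ in a Levi subgroup shows that all pairs are realizable for $g\geq1$.

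\ssec{The criterion and proof of $(a)$, $(b)$}

\sssec{Notation}
Let $(P_1,\lambda_1)$ be any realizable pair, not necessarily an HN type, and let $(P_2,\lambda_2)$ be any pair. For $w\in W_{1,2}$ let
$$\CZ_w\ \subset\ \Bun^{ss}_{P_1,\lambda_1}\times_{\Bun_G}\Bun_{P_2,\lambda_2}$$
be the locally closed locus of reductions in generic position $w$. Let $\CZ_w^{ss}$ be its open part where the second Levi bundle is semistable too. Whenever we speak of $\CZ_w^{ss}$ or of semistable data, we assume that $(P_2,\lambda_2)$ is realizable.

\begin{proposition}\label{key}
Every point of $\CZ_w$ is induced by the two ends of a gallery of type $w$, and the invariants $(\kappa^0,\kappa^\ell,n)$ of any such gallery form a $w$-datum. Conversely, for every $w$-datum $(\kappa_1,\kappa_2,n)$, the galleries inducing a point of $\CZ_w$ form a nonempty dense open substack of $\CG_w(\kappa_1,n)$. The same statements hold for $\CZ_w^{ss}$ and semistable $w$-data.
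\end{proposition}

\begin{proof}
The first assertion follows from Lemmas~\ref{join} and~\ref{degrees} and the description of $\Bun_P^{ss}$ in Section~\ref{recall}.

Now take a $w$-datum. The stack $\CG_w(\kappa_1,n)$ is nonempty by Proposition~\ref{exist}, and $\kappa^\ell=\kappa_2$ on it. Its galleries induce reductions of degrees $\lambda_1,\lambda_2$ in generic position $w$. By Proposition~\ref{ss} for $M_1$, the locus in $\Bun_{B_{M_1},\kappa_1}$ where the $M_1$-bundle is semistable is dense and open. Its preimage in $\CG_w(\kappa_1,n)$ is dense and open, because the map in Proposition~\ref{smooth}\,$(b)$ is smooth and hence open. If the datum is semistable, the same argument applies to $M_2$ at the other end, and we intersect the two dense open substacks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,$(a)$, $(b)$]
The intersection in $(a)$ is nonempty if and only if some $\CZ_w$ is, and the one in $(b)$ if and only if some $\CZ_w^{ss}$ is. By Proposition~\ref{key} this amounts to the existence of a $w$-datum, respectively a semistable one. By \eqref{floor}, a $w$-datum is the same as an expression
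$$w^{-1}\fl{\lambda_1}-\fl{\lambda_2}=\sum_{\beta\in\Inv(w)}n_\beta\check\beta+\sum_{i\in\mathcal I_{M_1}}m_i\,w^{-1}\check\alpha_i-\sum_{i\in\mathcal I_{M_2}}m'_i\,\check\alpha_i$$
with integers $n_\beta\geq0$, $m_i\geq0$ and $m_i'$. It is semistable if and only if all $m'_i\geq0$. These are the stated conditions.
\end{proof}

\ssec{The dimension and proof of $(c)$}

We must account for the choice of a gallery over a given point of $\CZ_w$. Write $L=L_w$ and $Q=Q_w$.

\begin{lemma}\label{fiber}
Let $z=(F_{P_1},F_{P_2})$ be a $k$-point of $\CZ_w$. There is a reduction $F_Q$ of $F_{P_2}$ to $Q$ such that taking the last term $F^\ell$ is a bijection from the galleries of type $w$ inducing $z$ to the $B$-reductions of $F_Q$.
\end{lemma}

\begin{proof}
Use the trivialization in the proof of Lemma~\ref{join}, and let $F_Q$ extend the point $wQ$. (This is one of the deeper reductions of \cite[Sec.~4.2]{Sch}.) A gallery inducing $z$ is the same as a pair of $K$-points of $G/B$ in relative position $w$ lying over $(P_1,wP_2)$. The group $G(K)$ is transitive on pairs in position $w$. So the pairs in question are the
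$$(whw^{-1}B,\ whB),\qquad h\in H(K),\quad H=w^{-1}P_1w\cap P_2 .$$
By \eqref{LQ} their second components run through all $K$-points of $wQ/B$.

The group $H\cap B$ is generated by $T$ and the root subgroups with $\beta>0$ and $w\beta\in R_+\cup R_{M_1}$. As $w^{-1}R_{M_1,+}\subset R_+$, all these roots have $w\beta>0$. Hence $H\cap B\subset w^{-1}Bw$, and the second component determines the first.
\end{proof}

The positive roots of $H$ are thus the elements of $R_+\smallsetminus\Inv(w)$, and by \eqref{LQ} its negative roots are those of $L$. Therefore
\begin{equation}\label{dimH}
\dim H=\dim B-\ell+|R_{L,+}| .
\end{equation}

\begin{proposition}\label{dim}
The dimension of $\CZ_w$ is the largest dimension of a $w$-datum. The dimension of $\CZ_w^{ss}$ is the largest dimension of a semistable $w$-datum.
\end{proposition}

\begin{proof}
The two proofs are identical, so we treat $\CZ_w$. Call $\kappa_2$ \emph{deep} if $-\langle\kappa_2,\beta\rangle>2g-2$ for all $\beta\in R_{L,+}$. Then $H^1(X,(\mathfrak q/\mathfrak b)_F)=0$ for every $B$-bundle $F$ of degree $\kappa_2$. So the scheme $\Sigma_z(\kappa_2)$ of $B$-reductions of $F_Q$ of degree $\kappa_2$ is empty, or smooth of pure dimension
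$$e(\kappa_2)=-\langle\kappa_2,2\rho_L\rangle-(g-1)|R_{L,+}| .$$
By \eqref{dimH} and Proposition~\ref{smooth}\,$(a)$, the dimension \eqref{d} of a datum equals $\dim\CG_w(\kappa_1,n)-e(\kappa_2)$.

Given a datum, shift it as in Section~\ref{shift}, taking for $\eta$ a large multiple of the sum of the positive coroots of $L$. This preserves its dimension and the inequalities on $\kappa_1,\kappa_2$, and makes $\kappa_2$ deep. By Proposition~\ref{key}, a dense open substack of $\CG_w(\kappa_1,n)$ maps to $\CZ_w$. By Lemma~\ref{fiber} the fibers have dimension at most $e(\kappa_2)$. Hence $\dim\CZ_w$ is at least the dimension of the datum.

For the opposite inequality, fix a deep lift $\kappa_2$ of $\lambda_2$. Only finitely many data have this second entry: we have $\kappa_1=w\kappa_2+\sum n_\beta w\check\beta$, the class of $\kappa_1$ in $\Lch_{G,P_1}$ is fixed, and the $w\check\beta$ are negative coroots outside $\check R_{M_1}$. Consider the disjoint union, over these data, of the open substacks in Proposition~\ref{key}. Let $A(\kappa_2)\subset\CZ_w$ be its image, a constructible subset. By Lemma~\ref{fiber}, the fiber over $z\in A(\kappa_2)$ maps bijectively onto $\Sigma_z(\kappa_2)$, so it has dimension exactly $e(\kappa_2)$. Hence $\dim A(\kappa_2)$ is at most the largest dimension of these data.

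Finally, by Drinfeld and Simpson \cite[Prop.~3]{DS}, every bundle on $X$ under a reductive group has Borel reductions whose degrees on all simple roots are arbitrarily negative. Applied to the Levi bundle of $F_Q$, this shows that the countably many sets $A(\kappa_2)$ cover $\CZ_w$. As $k$ is uncountable, the upper bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,$(c)$]
When $(P_1,\lambda_1)$ is an HN type, the fiber product $\bigcup_w\CZ_w$ maps onto the preimage of $\Bun_G^{P_1,\lambda_1}$ in $\Bun_{P_2,\lambda_2}$ by a finite bijective morphism (Section~\ref{recall}). The same holds for the semistable parts. Now apply Proposition~\ref{dim}.
\end{proof}

\section{The case of an elliptic curve and conclusion of proof}\label{S5}

Parts $(d)$ and $(e)$ are statements about root data. By part $(b)$, we may prove them by interpreting $\CH_G(P,\lambda)$ as the set of HN types of bundles induced from $\Bun^{ss}_{P,\lambda}$ on any one curve of positive genus. In this section $X$ is an elliptic curve over $\BC$.

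\ssec{Preliminaries on elliptic curves}

\sssec{Known facts}\label{ell}
In characteristic $0$, the vector bundle associated with a semistable bundle and an irreducible representation is semistable \cite[Thm.~3.18]{RR}. In particular the adjoint bundle of a semistable bundle is semistable of degree $0$. On $X$, a semistable vector bundle of positive slope has no $H^1$. Filtering $U(P)$ by normal subgroups with irreducible $M$-modules as quotients, we deduce that for an HN type $(P,\lambda)$ every bundle in $\Bun^{ss}_{P,\lambda}$ is induced from its Levi bundle through $M\subset P$.

We also use the theorem of Friedman and Morgan \cite{FM}: on a complex elliptic curve, the closure of the stratum of type $\tau$ is the union of the strata of the types $\geq\tau$.

\begin{lemma}\label{dominant}
If $\kappa\leq\phi_G(\lambda)$ lifts $\lambda\in\Lch_{G,G}$, then $\Bun_{B,\kappa}\to\Bun_{G,\lambda}$ is dominant.
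\end{lemma}

\begin{proof}
Let $\CU\subset\Bun_{B,\kappa}$ be the dense open substack of Proposition~\ref{ss}. It has dimension $d=-\langle\kappa,2\rho\rangle$. Let $\mathcal Y$ be the closure of its image. Then
$$\dim(\CU\times_{\Bun_G}\CU)\ \geq\ 2d-\dim\mathcal Y .$$
By Lemma~\ref{join}, each point of this fiber product comes from a gallery with $\kappa^0=\kappa^\ell=\kappa$ in a semistable bundle $F_G$. The differential of $b_\ell$ embeds $\sigma^*T_Z$ as a subsheaf of $(\mathfrak g/\mathfrak b)_{F^\ell}$, which has degree $d$. The cokernel is a quotient of $\mathfrak g_{F_G}$, so it has nonnegative degree. Hence $\chi(\sigma^*T_Z)\leq d$.

By Proposition~\ref{smooth}\,$(a)$, each of the countably many gallery stacks involved has dimension at most $2d$. So the fiber product has dimension at most $2d$, and $\dim\mathcal Y\geq0=\dim\Bun_{G,\lambda}$.
\end{proof}

\begin{corollary}\label{dense}
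Suppose that $\Bun^{ss}_{P_1,\lambda_1}\times_{\Bun_G}\Bun^{ss}_{P_2,\lambda_2}$ is nonempty. Then for $i=1,2$ its image in $\Bun_{M_i,\lambda_i}$ contains a dense open substack.
\end{corollary}

\begin{proof}
By Proposition~\ref{key} there are a semistable datum and a nonempty open substack of $\CG_w(\kappa_1,n)$ mapping to the fiber product. Its image in $\Bun_{B_{M_i},\kappa_i}$ is open by Proposition~\ref{smooth}\,$(b)$. Apply Lemma~\ref{dominant} to $M_i$.
\end{proof}

\ssec{Proof of $(e)$ and $(d)$}

\begin{proof}[Proof of Theorem~\ref{main}\,$(e)$]
Reductions of a $P'$-bundle to a parabolic $P\subset P'$ are the same as reductions of its Levi bundle to $P/U(P')$. Given a bundle in $\Bun^{ss}_{P_2,\lambda_2}$, extend it to $P'$ and take the canonical reduction of the $M'$-bundle. This gives a reduction of the same $G$-bundle lying in $\Bun^{ss}_{P,\lambda}$, for some $(P,\lambda)\in\CH_{M'}(P_2,\lambda_2)$. So the left side is contained in the right side.

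Conversely, let $(P,\lambda)\in\CH_{M'}(P_2,\lambda_2)$ and $\tau\in\CH_G(P,\lambda)$. Apply Corollary~\ref{dense} once to $M'$ and once to $G$. As $\Bun_{M,\lambda}$ is irreducible, we find a single semistable $M$-bundle $F_M$ with both of the following properties.
\begin{itemize}
\item[(1)] It is the Levi bundle of the canonical reduction of an $M'$-bundle $E$, where $E$ has a reduction to $P_2/U(P')$ of degree $\lambda_2$ with semistable Levi bundle.
\item[(2)] It is the Levi bundle of a $P$-bundle $F_P$ which induces a $G$-bundle of type $\tau$.
\end{itemize}
Let $F_{P'}$ be induced from $F_P$. Since $(P,\lambda)$ is an HN type for $M'$, Section~\ref{ell} shows that $E$ and the Levi bundle of $F_{P'}$ are both isomorphic to $F_M\times^MM'$. By (1), $F_{P'}$ therefore has a reduction lying in $\Bun^{ss}_{P_2,\lambda_2}$. By (2), $\tau\in\CH_G(P_2,\lambda_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,$(d)$]
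Put $\mu=\phi_{P_2}(\lambda_2)$. Let $P'\supset P_2$ be the parabolic whose Levi $M'$ has the roots orthogonal to $\mu$. For an $M'$-bundle induced from $\Bun^{ss}_{P_2,\lambda_2}$, the adjoint bundle is filtered by semistable bundles of degree $0$. So this $M'$-bundle is semistable, and $\CH_{M'}(P_2,\lambda_2)$ consists of a single pair, with parabolic $P'$ and slope $\mu$. By $(e)$ we may assume that $P_2=P'$, that is, $\langle\mu,\alpha_i\rangle<0$ for all $i\notin\mathcal I_{M_2}$.

Let $F_{P_2}\in\Bun^{ss}_{P_2,\lambda_2}$, and let $E_0=F_{M_2}\times^{M_2}G$. The reduction of $E_0$ to the parabolic opposite to $P_2$, conjugated by $w_0$, is its canonical reduction. So $E_0$ has the HN type $\tau^*$ of degree $w_0\lambda_2$ and slope $w_0\mu$. Conjugation by a central cocharacter of $M_2$ which contracts $U(P_2)$ gives a family over $\mathbb A^1$ with fibers $F_{P_2}\times^{P_2}G$ away from $0$ and $E_0$ at $0$. By the theorem of Friedman and Morgan, the type of $F_{P_2}\times^{P_2}G$ is $\leq\tau^*$.

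On the other hand, $(\mathfrak g/\mathfrak p_2)_{F_{P_2}}$ is filtered by semistable bundles of positive slope, so its $H^1$ vanishes. Hence $\Bun^{ss}_{P_2,\lambda_2}\to\Bun_G$ is smooth, and its image is an open neighborhood of $E_0$. By the same theorem, this neighborhood meets every stratum of type $\leq\tau^*$.
\end{proof}

\section{Proof of the complements}\label{S6}

The curve $X$ and the field $k$ are again arbitrary.

\ssec{Straightening and degenerations}

\begin{proof}[Proof of Corollary~\ref{corstraight}]
By $(e)$, a step does not change the union of the sets $\CH_G$ over the current list. For an HN type $\tau$ we have $\CH_G(\tau)=\{\tau\}$ by $(b)$, applied on a curve of positive genus. It remains to see that the process stops.

A step replaces the $M'$-antidominant slope $\mu$ by an $M'$-dominant slope $\nu\leq w_{0,M'}\mu$ having the same $W_{M'}$-average $\bar\mu$. Thus $\mu\leq\bar\mu\leq\nu$, and $\nu$ lies in the convex hull of $W_{M'}\mu$. All slopes lie in a fixed lattice, so only finitely many can appear. If $\langle\mu,\alpha_i\rangle<0$, the slope strictly increases. If $\langle\mu,\alpha_i\rangle=0$, the slope is unchanged and the parabolic grows.
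\end{proof}

\begin{proof}[Proof of Corollary~\ref{iso}]
Write $\tau'=(P,\lambda)$. Let $P_2$ have Levi $w_0Mw_0^{-1}$, and put $\lambda_2=w_0\lambda$. This pair is realizable and has antidominant slope. By $(b)$ and $(d)$, some bundle in $\Bun^{ss}_{P_2,\lambda_2}$ induces a $G$-bundle of type $\tau$. The family over $\mathbb A^1$ in the proof of $(d)$ can be formed on any curve, and its fiber at $0$ has type $\tau'$.
\end{proof}

\ssec{The case $G=\GL_n$}

\begin{proof}[Proof of Example~\ref{sub}]
We apply $(a)$. Let the edges of the polygon have ranks $m_c$ and slopes $\nu^{(c)}$. Elements $w\in W_{1,2}$ correspond to choices of $0\leq r_c\leq m_c$ with $\sum r_c=r$. The condition for $w$ reads
$$d\leq\sum_c\fl{r_c\nu^{(c)}},$$
with one exception. If $w=1$ and $\nu_r>\nu_{r+1}$, then $C_w\subset\BZ\check R_{M_2}$, and the condition is $d=N_r$.

The sum is always at most $N_r$, and equals $\fl{N_r}$ for $w=1$. This settles the case $\nu_r=\nu_{r+1}$. In the other case, an element $w\neq1$ moves a total rank $t\geq1$ from edges left of $r$ to edges right of $r$. The sum is then at most $N_r-\lceil t\nu_r\rceil+\fl{t\nu_{r+1}}$. For $x>y$ the number $\lceil x\rceil-\fl y-1$ counts the integers strictly between $y$ and $x$, so this bound is largest for $t=1$. It is attained by moving rank $1$ between the two edges adjacent to $r$.
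\end{proof}

\begin{proof}[Proof of Example~\ref{gl}]
We have $\fl{\lambda_1}=(a_i)$ and $\fl{\lambda_2}=(b_i)$. For $i<j$, draw an arrow $i\to j$ if $\nu_{w(i)}\leq\nu_{w(j)}$, and an arrow $j\to i$ if $i,j$ lie in one block. Then $C_w$ is generated by the vectors $e_p-e_q$ for the arrows $p\to q$. By the integral max-flow min-cut theorem, an integer vector with sum $0$ lies in this monoid if and only if it has nonnegative sum over every set which no arrow enters from outside. So (i)$\Leftrightarrow$(ii) is part $(b)$ of the theorem. The equivalence with (iii) is Corollary~\ref{corstraight}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{FF}]
Conditions (ii) and (iii) are numerical and equivalent, so we compare (i) with (iii). On the Fargues-Fontaine curve every vector bundle is a direct sum of stable bundles, and there is exactly one stable bundle of each rational slope \cite{FaFo}. By \cite[Thm.~1.1.2]{BFH} and the standard upper bound for the polygon of an extension, if $A,A'$ are semistable and $A$ has the smaller slope, then $E$ fits into a sequence $0\to A\to E\to A'\to0$ if and only if its polygon lies on or below that of $A\oplus A'$, with the same endpoints. For equal slopes the same holds by the classification.

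Apply this to the subquotient formed by two consecutive steps of a filtration, of weakly increasing slope. We find that a bundle has a filtration with semistable quotients along a given path if and only if it has one along some path obtained from it by the move in (iii) at these two edges. The moves terminate by Corollary~\ref{corstraight}. For a path with strictly decreasing slopes, such a filtration is the Harder-Narasimhan filtration. This proves (i)$\Leftrightarrow$(iii).
\end{proof}

\begin{thebibliography}{BFH+}

\bibitem[Be]{Beh} K. Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. 301 (1995).

\bibitem[BFH+]{BFH} C. Birkbeck, T. Feng, D. Hansen, S. Hong, Q. Li, A. Wang, L. Ye, \emph{Extensions of vector bundles on the Fargues-Fontaine curve}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[CT]{CT} M. Chen, J. Tong, \emph{Weakly admissible locus and Newton strata in $p$-adic Hodge theory}, arXiv preprint (2022).

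\bibitem[DS]{DS} V. Drinfeld, C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).

\bibitem[FF]{FaFo} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[FM]{FM} R. Friedman, J. W. Morgan, \emph{On the converse to a theorem of Atiyah and Bott}, J. Algebraic Geom. 11 (2002); arXiv:math/0006086.

\bibitem[HV]{HV} P. Hamacher, E. Viehmann, \emph{Irreducible components of minuscule affine Deligne-Lusztig varieties}, Algebra Number Theory 12 (2018).

\bibitem[Ha]{Har} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).

\bibitem[HZ]{HZ} G. H. Hitching, A. Zamora, \emph{Segre invariants of principal bundles over a curve}, arXiv:2604.22465.

\bibitem[Ho]{Hong} S. Hong, \emph{On certain extensions of vector bundles in $p$-adic geometry}, Math. Res. Lett. 30 (2023).

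\bibitem[RR]{RR} S. Ramanan, A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984), 269--291.

\bibitem[RT]{RT} B. Russo, M. Teixidor i Bigas, \emph{On a conjecture of Lange}, J. Algebraic Geom. 8 (1999); arXiv:alg-geom/9710019.

\bibitem[Schi]{Sch} S. Schieder, \emph{The Harder-Narasimhan stratification of the moduli stack of $G$-bundles via Drinfeld's compactifications}, Selecta Math. 21 (2015); arXiv:1212.6814.

\bibitem[Schl]{Schl} E. Schlesinger, \emph{Extensions of vector bundles on $\mathbb P^1$}, Comm. Algebra 28 (2000).

\end{thebibliography}

\end{document}
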